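\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\G{\mathbb{G}}
\def\sa{\mathsf{a}}
\def\sb{\mathsf{b}}
\def\st{\mathsf{t}}
\def\su{\mathsf{u}}
\def\sv{\mathsf{v}}
\def\bA{\mathbf{A}}
\def\bB{\mathbf{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[The Spectral Type of the Square Fibonacci Hamiltonian]{The Spectral Type of the Square Fibonacci Hamiltonian at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the almost sure spectral type of the square Fibonacci Hamiltonian, and of its analogues on $\Z^d$, for all values of the coupling constants. Let $D(V)$ be the almost sure dimension of the spectral measures of the one-dimensional operator at coupling $V$. For almost every choice of phases, the operator with couplings $V_1,\dots,V_d$ is purely absolutely continuous if $D(V_1)+\dots+D(V_d)>1$. In all other cases, including the critical one, it is purely singular continuous. Both regimes occur in every dimension $d\ge2$. The transition cannot be read off from the density of states: on an interval of couplings, the square Fibonacci Hamiltonian has an absolutely continuous density of states measure and almost surely purely singular continuous spectrum.
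\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

The standard model of an electron in a one-dimensional quasicrystal is the Fibonacci Hamiltonian
$$
[H_{V,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+V\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\psi(n)
$$
on $\ell^2(\Z)$, with $V>0$, $\omega\in\T$, and $\alpha=\frac{\sqrt5-1}{2}$. Its spectral type never changes. The spectrum $\Sigma_V$ has zero Lebesgue measure \cite{S89} and there are no eigenvalues \cite{DL}, so it is always purely singular continuous.

In higher dimensions one expects a transition. The simplest models are the separable operators
$$
H^{(d)}_{\mathbf V,\boldsymbol\omega}=\sum_{j=1}^d \mathrm{Id}\otimes\dots\otimes H_{V_j,\omega_j}\otimes\dots\otimes\mathrm{Id}
$$
on $\ell^2(\Z^d)$. The case $d=2$, $V_1=V_2$ is the square Fibonacci Hamiltonian. Numerical work of Even-Dar Mandel and Lifshitz \cite{EL06,EL08} on its off-diagonal version suggests that bands and extended states appear as the coupling decreases. This raises two questions. Does absolutely continuous spectrum appear, and if so, exactly where?

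The rigorous literature is concerned with the spectrum as a set and with the density of states; see \cite{DEG} for a survey. The spectrum has zero measure at large coupling \cite{DEGT}, and Damanik and Gorodetski \cite{DG11} proved that it is an interval at small coupling. With Solomyak \cite{DGS}, they showed that the density of states measure is absolutely continuous for almost every pair of small couplings. There are also couplings for which the spectrum has positive measure and the density of states measure is singular \cite{DG16}. More recently, Leclerc \cite{Le} obtained power decay for the Fourier transform of the one-dimensional density of states measure at small coupling.

None of these results produces absolutely continuous spectrum. The density of states measure is the phase average of the spectral measures, and an average of singular measures can be absolutely continuous. In this paper we study the spectral measures themselves and answer both questions for almost every phase.

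\subsection{Statement of the Main Results}

Let $\mu_{V,\omega}$ be the sum of the spectral measures of $H_{V,\omega}$ for the vectors $\delta_0$ and $\delta_{-1}$. Every spectral measure of $H_{V,\omega}$ is absolutely continuous with respect to it. Let $dN_V$ be the density of states measure. It is exact dimensional \cite{DG12,DGY}, and we write $D_N(V)$ for its dimension. The first theorem introduces the quantity that locates the transition.

\begin{Thm}\label{t.dim}
For every $V>0$ there is a number $D(V)$ such that, for almost every $\omega$,
$$
\lim_{r\to0}\frac{\log\mu_{V,\omega}(E-r,E+r)}{\log r}=D(V)\qquad\text{for $\mu_{V,\omega}$-almost every $E$.}
$$
The function $D$ is continuous, $0<D(V)<D_N(V)$, and
$$
\lim_{V\to0}D(V)=1,\qquad \lim_{V\to\infty}D(V)=0 .
$$
\end{Thm}

The following is our main result.

\begin{Thm}\label{t.main}
Let $d\ge2$ and $V_1,\dots,V_d>0$. For Lebesgue almost every $\boldsymbol\omega\in\T^d$, the operator $H^{(d)}_{\mathbf V,\boldsymbol\omega}$ has
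\begin{itemize}
\item[(a)] purely absolutely continuous spectrum if $D(V_1)+\dots+D(V_d)>1$;
\item[(b)] purely singular continuous spectrum if $D(V_1)+\dots+D(V_d)\le1$.
\end{itemize}
\end{Thm}

There is no exceptional set of couplings, and in particular the couplings may be equal.

\begin{Cor}\label{c.square}
If all couplings equal $V$, the spectrum is almost surely purely absolutely continuous for $d>1/D(V)$ and almost surely purely singular continuous for $d\le1/D(V)$. In particular, the square Fibonacci Hamiltonian is almost surely purely absolutely continuous exactly on the set $\{V: D(V)>\frac12\}$. This set is open and bounded, and it contains all sufficiently small $V$.
\end{Cor}

The density of states measure of $H^{(d)}_{\mathbf V,\boldsymbol\omega}$ is $dN_{V_1}*\dots*dN_{V_d}$. Because $D<D_N$, it remains absolutely continuous after the spectrum has become singular.

\begin{Thm}\label{t.dos}
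If $D_N(V_1)+\dots+D_N(V_d)>1$, then $dN_{V_1}*\dots*dN_{V_d}$ is absolutely continuous. There is a non-empty open interval of couplings on which the square Fibonacci Hamiltonian has an absolutely continuous density of states measure and, for almost every pair of phases, purely singular continuous spectrum.
\end{Thm}

Two questions are left open here. We do not prove that $D$ is monotone, so we do not claim that $D(V)=\frac12$ has only one solution. We also say nothing about individual phases, such as $\boldsymbol\omega=0$.

\subsection{Overview of the Paper}

Section~\ref{s.prelim} collects known facts about the trace map and computes the normal form at one periodic point.

In Section~\ref{s.meas} we describe the spectral measures by products of $2\times2$ matrices. These products are driven by two symbolic sequences, one coding the energy and one coding the phase. The resulting measures resemble those of Kusuoka \cite{Ku}. Theorem~\ref{t.dim} is proved there.

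Section~\ref{s.equi} shows that the lengths of the small pieces of $\Sigma_V$ do not concentrate, even at very fine resolution. The mechanism is that of Chernov \cite{Ch} and Dolgopyat \cite{Do}. The nonlinearity comes from the Anosov cocycle \cite{HK}. Its use for the trace map is due to Leclerc \cite{Le}, who built on \cite{TZ}.

Theorems~\ref{t.main} and \ref{t.dos} are proved in Section~\ref{s.hd}. The idea of applying a Marstrand-type average to the small pieces of a convolution goes back to Hochman and Shmerkin \cite{HS}. We obtain absolute continuity by summing $L^1$ norms of Littlewood--Paley pieces, as Algom, Rodriguez Hertz, and Wang \cite{ARW} and Jin and Sahlsten \cite{JS} do for self-conformal and self-similar measures. The measures $\mu_{V,\omega}$ are not of that kind, since they depend on the phase and their weights are matrix products.

\section{Preliminaries}\label{s.prelim}

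We fix $V>0$ and usually omit it from the notation. Constants $c,C>0$ and $\theta\in(0,1)$ may depend on $V$ and change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. Matrix norms are Hilbert--Schmidt norms, and $\E$ denotes integration over the phases. We put $\phi=\frac{1+\sqrt5}{2}$ and $\beta=\phi^2$.

\subsection{The Trace Map and Previous Results}

Label a site $\sa$ if its potential is $V$ and $\sb$ if it is $0$. The potentials then belong to the subshift of the substitution $\varsigma(\sa)=\sa\sb\sa$, $\varsigma(\sb)=\sa\sb$. The transfer matrix $\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$ across a site $j$ with potential $v$ maps $(\psi(j),\psi(j-1))$ to $(\psi(j+1),\psi(j))$. Let $z_{2n+1}$ and $z_{2n}$ be the traces of the transfer matrices across $\varsigma^n(\sa)$ and $\varsigma^n(\sb)$, and let $z_{-1}=2$. Then
\begin{equation}\label{e.trace}
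z_{k+1}+z_{k-2}=z_kz_{k-1},\qquad z_{k+1}^2+z_k^2+z_{k-1}^2-z_{k+1}z_kz_{k-1}=4+V^2 .
\end{equation}
So $(z_{k+1},z_k,z_{k-1})$ is the orbit of $\ell(E)=(E-V,E,2)$ under the trace map $T(x,y,z)=(xy-z,x,y)$ on the smooth surface $S=\{x^2+y^2+z^2-xyz=4+V^2\}$. We work with $f=T^2|_S$, which preserves an area form. Let $\Omega\subset S$ be the set of points with bounded full orbit.

\begin{Thm}\label{t.known}
The following hold for every $V>0$.
\begin{itemize}
\item[(a)] {\rm\cite{Cas,DG09,Can}} $\Omega$ is a locally maximal, topologically mixing hyperbolic Cantor set of $f$, with entropy $\log\beta$.
\item[(b)] {\rm\cite{S87,DGY}} $E\in\Sigma$ if and only if $\ell(E)$ lies on a stable manifold of $\Omega$. All these intersections are transversal.
\item[(c)] {\rm\cite{DG12,DGY}} The measure $dN$ is the projection to $\ell$, along stable manifolds, of the normalized restriction of the measure of maximal entropy to a Markov rectangle. If $\chi$ is the positive Lyapunov exponent of the measure of maximal entropy of $f$, then $D_N=\log\beta/\chi<1$. The function $D_N$ is continuous, and it tends to $1$ as $V\to0$ and to $0$ as $V\to\infty$.
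\end{itemize}
\end{Thm}

\subsection{Coding of the Energy}

The map $f$ acts on the bundle $\widehat S$ of tangent directions of $S$, and $\tau(q,\R v)=\log(|Df\,v|/|v|)$ is a smooth function on $\widehat S$. We identify $\Omega$ with the set of its unstable directions. This identification is bi-Lipschitz \cite[Appendix~1]{PT}. We choose the metric so that $\tau>0$ on $\Omega$, and set
$$
\Lambda_n(x)=\exp\sum_{j=0}^{n-1}\tau(f^jx).
$$

Fix a Markov partition of $\Omega$ into small disjoint rectangles. It identifies $\Omega$ with a mixing subshift of finite type that has $\asymp\beta^n$ words of length $n$. We call its sequences \emph{itineraries}.

Put $p_n(E)=f^{n_0+n}(\ell(E))$. By Theorem~\ref{t.known}(b) and the inclination lemma, for large $n_0$ we can split $\Sigma$ into finitely many compact pieces with the following property. Over each piece, the curve $p_0$ is $C^1$-close to an unstable manifold and crosses one rectangle. The forward itinerary is then a bijection from the piece onto the set of one-sided sequences that begin with this rectangle.

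We fix one piece and call a word \emph{initial} if it begins with the corresponding rectangle. From now on $\mu_\omega$ and $dN$ are restricted to this piece. Since there are finitely many pieces, it suffices to prove our statements for these restrictions.

Let $x(E)\in\widehat S$ be the point $p_0(E)$ together with the direction of $p_0'(E)$. Let $\mathcal K$ be the union of $\Omega$ and the forward orbits of the points $x(E)$. It is compact, and these orbits are dense in it.

For each letter fix one admissible past and one admissible future. Extending a word $e=e_0\dots e_{n-1}$ by them gives a point $x_e\in\Omega$, and we set $\Lambda(e)=\Lambda_n(x_e)$. If $e$ is initial, let $I_e$ be the set of energies whose itinerary begins with $e$. Let $E_e\in I_e$ be the energy with the forward itinerary of $x_e$, and put
$$
\sigma(e)=|p_n'(E_e)|=|p_0'(E_e)|\,\Lambda_n(x(E_e))\asymp\Lambda(e).
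$$

We use the following standard distortion estimates; see \cite[Chapter~4 and Appendix~1]{PT} and, for (c), the limit geometries of \cite{MY}. The contraction rate in (a) is $1/\Lambda_j$ because $f$ preserves area.

\begin{Prop}\label{p.standard}
{\rm(a)} We have $\Lambda_n\ge c\theta^{-n}$ on $\mathcal K$. If $x,x'\in\mathcal K$ have the same forward itinerary, then
$$
\dist(f^jx,f^jx')\le C/\Lambda_j(x),\qquad j\ge0 .
$$
If $x,x'\in\Omega$ have the same itinerary at all places less than $n$, then
$$
\dist(f^jx,f^jx')\le C\Lambda_j(x)/\Lambda_n(x),\qquad 0\le j\le n .
$$
For points of $\Omega$, both bounds are sharp up to a constant $C_k$ if the itineraries differ within $k$ places of the range where they are assumed to agree. Changing the itinerary of $E$ only at distance at least $l$ from $j$ moves $f^jx(E)$ by $O(\theta^l)$.

{\rm(b)} We have $\Lambda(ee')\asymp\Lambda(e)\Lambda(e')$. If $e$ is the longest common prefix of the itineraries of $E$ and $E'$, then $|E-E'|\asymp1/\Lambda(e)$.

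{\rm(c)} There are numbers $\zeta(u,v)$, bounded uniformly, with the following property. If $wv$ is initial and $u$ is a suffix of $w$, then
$$
\sigma(w)(E_{wv}-E_w)=\pm\zeta(u,v)+O(\theta^{|u|}),
$$
with a sign that does not depend on $v$. For distinct $v,v'$ of equal length with longest common prefix $e$, we have $|\zeta(u,v)-\zeta(u,v')|\asymp1/\Lambda(e)$.
\end{Prop}

In (c), $\zeta(u,v)$ is the coordinate of $f^{|u|}x_{uv}$ in the linearizing parametrization of the unstable manifold of $f^{|u|}x_u$. Theorem~\ref{t.known}(c) gives
\begin{equation}\label{e.N}
dN(I_e)\asymp\beta^{-|e|}.
\end{equation}

Call a word \emph{$L$-minimal} if it has $\Lambda\ge L$ and none of its proper prefixes does. Such words have $\Lambda\asymp L$ and length $\asymp\log L$. Their cylinders form a partition, so the sum of $\beta^{-|e|}$ over them is $\asymp1$.

\subsection{Coding of the Phase}

A \emph{tile of level $n$ and type $\st\in\{\sa,\sb\}$} is a copy of $\varsigma^{n_0+n}(\st)$. For every $n$, each potential has a unique decomposition into tiles of level $n$, and these decompositions are nested; see \cite{DL}. A tile of level $n+1$ has three or two children of level $n$.

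A \emph{digit} records the type of a parent and the choice of one of its children. The tiles containing the origin define digits $o_0(\omega),o_1(\omega),\dots$, where $o_n$ locates the tile of level $n$ inside the tile of level $n+1$. Admissible digit sequences form a mixing subshift of finite type with $\asymp\beta^n$ words of length $n$.

Let $\mathcal F_n$ be the finite $\sigma$-algebra on $\T$ generated by the type of the level $n$ tile containing the origin and the position of the origin in it. Its atoms have measure $\asymp\beta^{-n}$, and so does the set of phases with a given digit word of length $n$. The tiles containing the origin almost surely exhaust $\Z$. Hence the $\mathcal F_n$ increase to the Borel $\sigma$-algebra modulo null sets.

\subsection{A Fixed Point and its Normal Form}

Let $P>4$ solve $P^2-3P=4+V^2$, and let $\su,\sv>0$ satisfy $\su+\sv=\su\sv=P$. The sequence that equals $\su$ at even places and $\sv$ at odd places solves \eqref{e.trace}. So $p_*=(\sv,\su,\sv)\in\Omega$ is a fixed point of $f$. By Moser's theorem \cite{Mo}, there are analytic coordinates near $p_*$ in which
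\begin{equation}\label{e.normal}
f(X,Y)=(\nu X,\nu^{-1}Y),\qquad \nu=\lambda\,(1+\varkappa XY+O(X^2Y^2)),\qquad|\lambda|>1 .
\end{equation}

\begin{Lm}\label{l.twist}
For every $V>0$ we have $\lambda+\lambda^{-1}=2P-1>7$ and $\varkappa\ne0$.\footnote{The same fixed point is used in \cite{Le} for small $V$. We do not use the asymptotic evaluation given there. Our formula \eqref{e.gamma} is exact, and it tends to zero with $V$.}
\end{Lm}

\begin{proof}
Put $a=\sqrt{\sv+1}$, $b=\sqrt{\su+1}$, and $\kappa=ab$. Then $\kappa^2=2P+1$ and $a^2+b^2=P+2$. With $\rho=\sqrt\nu$, write $z_k=\mathcal U(\rho^kX,\rho^{-k}Y)$ for even $k$ and $z_k=\mathcal V(\rho^kX,\rho^{-k}Y)$ for odd $k$. The recursion implies
\begin{equation}\label{e.odd}
z_{k+2}-z_{k-2}=(z_k+1)(z_{k+1}-z_{k-1}).
\end{equation}
The linear terms of \eqref{e.odd}, for even and for odd $k$, give $(\rho+\rho^{-1})^2=\kappa^2$ at the origin. This is the formula for $\lambda$. They also show that, after rescaling $X$ and $Y$,
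\begin{align*}
\mathcal U+1&=b^2\big(1+a(X+Y)+a_2X^2+a_0XY+a_3X^2Y+\cdots\big),\\
\mathcal V+1&=a^2\big(1+b(X+Y)+b_2X^2+b_0XY+b_3X^2Y+\cdots\big).
\end{align*}
Write $\rho+\rho^{-1}=\kappa+\gamma XY+\cdots$. We have to show that $\gamma\neq0$.

Divide \eqref{e.odd} by $\rho-\rho^{-1}$. The coefficients of $X^2$ give
$$
(2P-1)a_2=a^2(b_2+1),\qquad(2P-1)b_2=b^2(a_2+1),
$$
so $a_2+b_2=\frac{2P+7}{2(2P-3)}$. For even $k$, the coefficient of $X^2Y$ gives
$$
\frac\gamma\kappa+\frac{a_3}a=\frac{b_3}b+a^2b_2+a_0-a_2 .
$$
For odd $k$ we get the same equation with the letters $a$ and $b$ exchanged. Their sum is
\begin{equation}\label{e.sum}
\frac{2\gamma}{\kappa}=(2P-2)(a_2+b_2)-(P+2)+a_0+b_0=\frac{4P-1}{2P-3}+a_0+b_0 .
\end{equation}

Let $\dot\su=b^2a_0$ and $\dot\sv=a^2b_0$ be the coefficients of $XY$ in $\mathcal U$ and $\mathcal V$, and let $\dot P=\dot\su+\dot\sv$. The coefficients of $XY$ in the two equations \eqref{e.trace} give
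\begin{gather*}
\sv\dot\su+\su\dot\sv=\dot P-\kappa^4,\\
(2\su-\sv^2)\dot\su+(4\sv-2\su\sv)\dot\sv+\kappa^2\big(2b^2+4a^2-\su a^2(2P-1)-2\sv\kappa^2\big)=0 .
\end{gather*}
By the first equation, the first two terms of the second add up to $(2P-3)\dot P+(3+\sv)\kappa^4$. Therefore $(2P-3)\dot P=\kappa^2(4P^2-10P-9)$, and
$$
a_0+b_0=\frac{2\dot P-\kappa^4}{\kappa^2}=\frac{4P^2-16P-15}{2P-3}.
$$
Inserting this in \eqref{e.sum}, we find
\begin{equation}\label{e.gamma}
\frac{2\gamma}\kappa=\frac{4(P^2-3P-4)}{2P-3}=\frac{4V^2}{2P-3}\neq0 .\qedhere
\end{equation}
\end{proof}

\section{The Spectral Measures}\label{s.meas}

\subsection{Renormalized Transfer Matrices}

Every point of $S$ has the form $(\tr\bA,\tr\bB,\tr\bA\bB^{-1})$ with $\bA,\bB\in\mathrm{SL}(2,\R)$. The commutator of the pair has trace $2+V^2\ne2$, so $\bA$ and $\bB$ have no common eigenvector. Consequently the pair is unique up to conjugation by a real matrix of determinant $\pm1$, that matrix is unique up to sign, and locally in $\R^3$ the pair can be chosen smoothly; see \cite{Go}.

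Make such a choice $(\bA(p),\bB(p))$ near each rectangle. Define $\mathbf C(p)$, locally smooth and of determinant $\pm1$, by
$$
\mathbf C(p)\,\big(\bA\bB\bA,\ \bB\bA\big)(p)\,\mathbf C(p)^{-1}=(\bA,\bB)(fp).
$$
For a digit $o$, let $\Pi_o$ be $I$, $\bA$, or $\bB\bA$, according to whether $o$ selects the first, second, or third child. Put $K(o,p)=\mathbf C(p)\Pi_o(p)^{-1}$. For a digit word $o$ and $x\in\mathcal K$, put
$$
K_{j,n}(o,x)=K(o_{n-1},f^{n-1}x)\cdots K(o_j,f^jx),\qquad K_n=K_{0,n}.
$$
These matrices have determinant $\pm1$, so each has the same norm as its inverse.

These products have a concrete meaning. Let $\Gamma_0(E)$, of determinant $\pm1$, conjugate the transfer matrices across the two tiles of level $0$ to $(\bA,\bB)(p_0(E))$. It is bounded on $\Sigma$. Let $\Gamma_{n+1}=\mathbf C(p_n)\Gamma_n$. The \emph{coordinates} of a solution $\psi$ of $H_\omega\psi=E\psi$ on a tile of level $n$ with leftmost site $j$ are $\Gamma_n(\psi(j),\psi(j-1))^T$. Then $K(o,p_n(E))$ maps the coordinates on a child to the coordinates on its parent.

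\begin{Lm}\label{l.irr}
For all $x\in\mathcal K$, all unit vectors $U,U'$, and any two types, there is a digit word $o$ of length $3$ leading from a tile of the first type to a tile of the second type such that $|\langle U',K_3(o,x)^{-1}U\rangle|\ge c$. The same holds with $K_3$ in place of $K_3^{-1}$.
\end{Lm}

\begin{proof}
By compactness it suffices to show that the inner products do not all vanish. If they did, the line orthogonal to $U'$ would be invariant under the transfer matrices between consecutive subtiles of the first type. Both $\varsigma^3(\sa)$ and $\varsigma^3(\sb)$ begin with $\sa\sb\sa\sa\sb\sa\sb$. So these matrices include those of the words $\sa\sb$ and $\sa$ if the first type is $\sa$, and those of $\sb\sa\sa$ and $\sb\sa$ if it is $\sb$. In both cases $\bA$ and $\bB$ would have a common eigenvector.

The last claim follows from $K^{-1}=\pm J^{-1}K^TJ$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
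\end{proof}

Let $Q^\st_n(U)$ be the sum of $\psi(j)^2$ over a tile of level $n$ and type $\st$, where $\psi$ is the solution with coordinates $U$ on this tile. These quadratic forms depend on $E$ and satisfy
\begin{equation}\label{e.Qrec}
Q^\st_{n+1}(U)=\sum_{o}Q_n^{\mathrm{child}(o)}\big(K(o,p_n)^{-1}U\big),
\end{equation}
where $o$ runs over the digits with parent type $\st$.

\begin{Lm}\label{l.Q}
We have $Q_n^\st(U)\asymp\Lambda_n(x(E))|U|^2$, uniformly in $n$, $\st$, and $E\in\Sigma$. Moreover, for all $x\in\mathcal K$,
\begin{equation}\label{e.K}
\sum_{|o|=n}\|K_n(o,x)\|^2\asymp\Lambda_n(x),\qquad \|K_n(o,x)\|^2\le C\theta^n\Lambda_n(x).
\end{equation}
\end{Lm}

\begin{proof}
Let $M_n=\|Q_n^\sa\|+\|Q_n^\sb\|$. By \eqref{e.Qrec} and Lemma~\ref{l.irr}, we have $M_{n+1}\le CM_n$ and $Q^\st_{n+3}(U)\ge cM_n|U|^2$. Hence $Q_n^\st(U)\asymp M_n|U|^2$ and $M_{n+1}\asymp M_n$.

If $\mathbf M$ is the transfer matrix across a tile and $Q$ is the matrix of $\sum\psi(j)^2$ in the original basis, the product rule gives $\mathbf M^{-1}\partial_E\mathbf M=JQ$. So, up to sign, the derivatives of the first two components of $p_n(E)$ are
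$$
\tr\big(\bA(p_n)JQ_n^\sa\big)\quad\text{and}\quad\tr\big(\bB(p_n)JQ_n^\sb\big).
$$
The third component of $p_n$ is the first component of $p_{n-1}$. Thus $|p_n'|\le CM_n$.

For the reverse inequality, we first show that every bounded forward solution of \eqref{e.trace} has some $|z_k|<2$. If not, take a two-sided solution in its limit set for which $M=|z_0|$ is maximal. From $z_0z_1=z_2+z_{-1}$ we get $|z_1|=2$ and $|z_{-1}|=M$. From $z_0z_{-1}=z_1+z_{-2}$ we get $|z_{-1}|=2$. So all $|z_k|$ equal $2$. Then $z_1z_0z_{-1}=8$, which forces $V=0$.

By compactness of $\mathcal K$, for each $n$ there is $n'\in[n,n+C]$ such that $\bA(p_{n'})$ or $\bB(p_{n'})$ has trace of modulus at most $2-c$. Conjugation to a rotation shows that
$$
|\tr(\mathbf MJQ)|\ge\sqrt{4-(\tr\mathbf M)^2}\,\sqrt{\det Q}
$$
for elliptic $\mathbf M$ and positive $Q$. Hence $|p_n'|\asymp|p'_{n'}|\ge cM_n$. This proves the first claim.

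Iterating \eqref{e.Qrec} from level $j$ to level $j+n$ now gives the first part of \eqref{e.K} at $x=f^jx(E)$. Every parent has at least two children, so each term of \eqref{e.Qrec} is at most $(1-c)Q_{n+1}^\st(U)$. This gives the second part at the same points. These points are dense in $\mathcal K$.
\end{proof}

\begin{Lm}\label{l.hol}
Let $0\le j\le n$.

{\rm(a)} If $x,x'\in\mathcal K$ have the same forward itinerary, then $K_{j,n}(o,x')=K_{j,n}(o,x)(I+O(\theta^j))$. The two values of $\Lambda_n/\Lambda_j$ have ratio $\exp O(\theta^j)$.

{\rm(b)} If $x,x'\in\Omega$ have the same itinerary at all places less than $n$, then $K_j(o,x')=(I+O(\theta^{n-j}))K_j(o,x)$. The two values of $\Lambda_j$ have ratio $\exp O(\theta^{n-j})$.
\end{Lm}

\begin{proof}
Write $K(o_i,f^ix')=(I+\epsilon_i)K(o_i,f^ix)$, so that $\|\epsilon_i\|\le C\dist(f^ix,f^ix')$.

In (a), $K_{j,n}(o,x)^{-1}K_{j,n}(o,x')$ is the ordered product of the matrices $I+K_{j,i+1}^{-1}\epsilon_iK_{j,i+1}$, $j\le i<n$. By \eqref{e.K} and Proposition~\ref{p.standard}(a), the $i$th factor is within $C\theta^{i-j}/\Lambda_j$ of $I$.

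In (b), $K_j(o,x')K_j(o,x)^{-1}$ is the ordered product of the matrices $I+K_{i+1,j}\epsilon_iK_{i+1,j}^{-1}$, $0\le i<j$. The $i$th factor is within $C\theta^{j-i}\Lambda_j/\Lambda_n$ of $I$.

The claims about $\Lambda$ hold because $\tau$ is Lipschitz.
\end{proof}

\subsection{Weights of Cylinders}

Let $Y$ be the product of the digit shift and the itinerary shift. For a word $y=(o,e)$ of $Y$ of length $n$, define $\Lambda(y)=\Lambda(e)$ and
$$
m(y)=m(o,e)=\frac{\|K_n(o,x_e)\|^2}{\Lambda(e)} .
$$
By Lemma~\ref{l.hol}, replacing $x_e$ by any point of $\mathcal K$ whose itinerary begins with $e$ changes $m$ by a bounded factor. So does adding or removing a letter. From this and \eqref{e.K} we get
\begin{equation}\label{e.m}
m(yy')\le Cm(y)m(y'),\qquad \sum_{o}m(o,e)\asymp1,\qquad m(y)\le C\theta^{|y|}.
\end{equation}
Lemma~\ref{l.irr} and the mixing of the itinerary shift give an integer $k_0$ with the following property. For all words $y,y'$ there is a word $y''$ of length $k_0$ such that
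\begin{equation}\label{e.quasi}
m(yy''y')\ge c\,m(y)m(y').
\end{equation}
The connecting itinerary can be prescribed here, since only the digits are used to avoid cancellation.

Write $o|_n$ for the first $n$ digits of $\omega$, and define
$$
\nu^n_\omega=\sum_{e\text{ initial},\ |e|=n}m(o|_n,e)\,\delta_{E_e}.
$$

\begin{Prop}\label{p.weights}
{\rm(a)} For initial words $e$ of length $n$, we have $\E[\mu_\omega(I_e)\mid\mathcal F_n]\asymp m(o|_n,e)$.

{\rm(b)} For every digit word $o$ of length $n$, we have $\sum_{|e|=n}m(o,e)\le C$.

{\rm(c)} For almost every $\omega$, every weak limit point $\nu$ of $(\nu_\omega^n)$ satisfies $\mu_\omega\le C\nu$. Moreover, $\mu_\omega(I_e)\le Cm(o|_{|e|},e)$ for all initial $e$.
\end{Prop}

\begin{proof}
(a) Fix an atom $\mathcal P$ of $\mathcal F_n$, with digit word $o$. Let $\mathcal J$ be a tile of level $n+3$ in the potential with phase $\omega$, and let $\mathcal J'=\{j\in\mathcal J:\omega+j\alpha\in\mathcal P\}$. Take $E\in I_e$, put $x=x(E)$, and let $\psi$ be a real solution with coordinates $U$ on $\mathcal J$. By Lemmas~\ref{l.irr} and \ref{l.Q},
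\begin{align*}
\sum_{j\in\mathcal J'}\big(\psi(j)^2+\psi(j-1)^2\big)&\asymp\sum_{o'}\big|K_n(o,x)^{-1}K_3(o',f^nx)^{-1}U\big|^2\\
&\asymp\|K_n(o,x)\|^2|U|^2\asymp m(o,e)\sum_{j\in\mathcal J}\psi(j)^2 .
\end{align*}
Here $o'$ runs over the subtiles of $\mathcal J$ of level $n$ that have the type specified by $\mathcal P$.

This is a comparison of two quadratic forms in the initial data of $\psi$. Integrating it over $I_e$ against the $2\times2$ spectral matrix measure of $H_\omega$ gives
$$
\sum_{j\in\mathcal J'}\mu_{\omega+j\alpha}(I_e)\asymp m(o,e)\sum_{j\in\mathcal J}\langle\delta_j,\chi_{I_e}(H_\omega)\delta_j\rangle .
$$
Sum over the tiles in a long interval and apply the ergodic theorem. The result is $\int_{\mathcal P}\mu_\omega(I_e)\,d\omega\asymp m(o,e)\,dN(I_e)$. Now use \eqref{e.N} and $|\mathcal P|\asymp\beta^{-n}$.

(b) For the sum over initial words this follows from (a), since $\mu_\omega(\R)\le2$. For the other words, prepend an initial word of bounded length. By \eqref{e.quasi}, this can be done with a bounded loss and with one of boundedly many digit words.

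(c) By (a), $\E[\mu_\omega(I_e)\mid\mathcal F_n]\le C\nu_\omega^n(I_e)$ for $n\ge|e|$. The left side converges to $\mu_\omega(I_e)$ almost surely, and the sets $I_e$ are open and closed in $\Sigma$. This gives the first claim. The second follows because $\nu^n_\omega(I_e)\le Cm(o|_{|e|},e)$ by \eqref{e.m} and (b).
\end{proof}

\subsection{The Dimension}

We use a theorem of Feng \cite[Theorem~5.5]{Fe}. Let $m$ be a positive function on the words of a mixing subshift of finite type that satisfies $m(yy')\le Cm(y)m(y')$ and \eqref{e.quasi}. Let $\Pi=\lim\frac1n\log\sum_{|y|=n}m(y)$. Then there is an ergodic invariant measure $\G$ with $\G[y]\asymp e^{-\Pi|y|}m(y)$. It is the unique invariant measure that maximizes the entropy plus $\lim\frac1n\int\log m$, and the maximum equals $\Pi$.

In our case $\Pi=\log\beta$ by \eqref{e.m}, so
\begin{equation}\label{e.gibbs}
\G[o,e]\asymp\beta^{-n}m(o,e).
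\end{equation}
By Proposition~\ref{p.weights}(a), the joint law of the digits of $\omega$ and the itinerary of $E$ under $d\mu_\omega(E)\,d\omega$ is bounded by $C\G$. The itinerary marginal of $\G$ gives mass $\asymp\beta^{-n}$ to each cylinder, so it is the measure of maximal entropy. By the Birkhoff and Shannon--McMillan--Breiman theorems, for $\G$-almost every $y$,
\begin{equation}\label{e.lln}
\frac1n\log\Lambda(y|_n)\to\chi,\qquad-\frac1n\log m(y|_n)\to h:=h(\G)-\log\beta .
\end{equation}
We define $D=h/\chi$.

\begin{Lm}\label{l.ld}
Let $0<s<D$. Then the words $y$ of length $n$ with $m(y)>\Lambda(y)^{-s}$ satisfy $\sum\beta^{-n}m(y)\le C_se^{-c_sn}$.
\end{Lm}

\begin{proof}
For $0<\varepsilon\le1$, let
$$
Z_n(\varepsilon)=\sum_{|y|=n}\beta^{-n}m(y)\big(m(y)\Lambda(y)^s\big)^\varepsilon .
$$
Then $Z_{n+n'}\le C_0Z_nZ_{n'}$, with $C_0$ independent of $\varepsilon$. By \eqref{e.gibbs}, \eqref{e.lln}, and bounded convergence, $\limsup_nZ_n(M/n)\le Ce^{-M(D-s)\chi}$ for each $M>0$. Choosing first $M$ and then $n$ large, we find $n$ and $\varepsilon$ with $C_0Z_n(\varepsilon)<1$. For this $\varepsilon$, the sequence $Z_n(\varepsilon)$ decays exponentially. It bounds the sum in the statement.
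\end{proof}

\begin{Lm}\label{l.nonflat}
It is not true that $m(y)\asymp\beta^{-|y|}$ for all words $y$.
\end{Lm}

\begin{proof}
Suppose it is true. Consider the matrices $(\beta/\lambda)^{3/2}K_3(o,p_*)$, where $o$ leads from type $\sa$ to type $\sa$. All their products have norm $\asymp1$ and hence spectral radius $1$. By Lemma~\ref{l.irr} they have no common invariant line. Protasov and Voynov \cite{PV} showed that the invertible elements of an irreducible semigroup with constant spectral radius $1$ are orthogonal in a common basis. Taking determinants gives $\lambda=\beta$. But $\beta+\beta^{-1}=3$, which contradicts Lemma~\ref{l.twist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dim}]
\emph{Exact dimension.} By Proposition~\ref{p.weights}(b), the cylinders $I_e$ of length $n$ with $\mu_\omega(I_e)<n^{-2}m(o|_n,e)$ have total mass at most $Cn^{-2}$. Combine this with the Borel--Cantelli lemma, Proposition~\ref{p.weights}(c), and \eqref{e.lln}. We get $\frac1n\log\mu_\omega(I_{e|_n})\to-h$ for almost every $\omega$ and $\mu_\omega$-almost every $E$. By Proposition~\ref{p.standard}(b), the local dimension is $h/\chi=D$.

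\emph{The inequalities.} We have $h>0$ by \eqref{e.m}. The entropy of $Y$ is $2\log\beta$, so $h\le\log\beta$. Equality would make $\G$ the measure of maximal entropy of $Y$, which Lemma~\ref{l.nonflat} excludes. Thus $0<D<D_N$. In particular $D\to0$ as $V\to\infty$.

\emph{Continuity.} For couplings near $V$, structural stability lets us use the same shift $Y$. The functions $K$ and $\tau$ on $Y$ depend continuously on the coupling. So the functional
$$
\mathcal L(V,\G')=\inf_n\frac1n\int\log\frac{\|K_n\|^2}{\Lambda_n}\,d\G'
$$
is jointly upper semicontinuous. The entropy is also upper semicontinuous. Let $V_k\to V$ and $\G_{V_k}\to\G'$. Then
$$
\log\beta=h(\G_{V_k})+\mathcal L(V_k,\G_{V_k})\quad\text{implies}\quad\log\beta\le h(\G')+\mathcal L(V,\G').
$$
By uniqueness, $\G'=\G_V$ and equality holds. Two upper semicontinuous terms whose sum converges to its limiting value must each converge. So $h(\G_V)$ is continuous in $V$, and so is $D$.

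\emph{Small coupling.} In this step, $C$ and $c$ are absolute constants. Fix $E$ and put $q_n^\st=\sqrt{\det Q_n^\st}$. By \eqref{e.Qrec} and Minkowski's determinant inequality,
$$
q^\sa_{n+1}\ge2q_n^\sa+q_n^\sb,\qquad q_{n+1}^\sb\ge q_n^\sa+q_n^\sb .
$$
Let $q_n=\phi q_n^\sa+q_n^\sb$. Then $q_{n+1}=\beta e^{\varepsilon_n}q_n$ with $\varepsilon_n\ge0$, and $q_n/\phi\le q^\st_{n+1}\le q_{n+1}$. Put $\bar\varepsilon_n=\varepsilon_{n-1}+\varepsilon_n$.

Let $\pi_o^+\ge\pi_o^-$ be the eigenvalues of the term indexed by $o$ in \eqref{e.Qrec}, relative to the form $Q^\st_{n+1}$. Then
$$
r_o:=\sqrt{\pi_o^+\pi_o^-}=q_n^{\mathrm{child}(o)}/q^\st_{n+1}\ge ce^{-\bar\varepsilon_n}.
$$
Since $\sum_o(\pi_o^++\pi_o^-)=2$, we also have
$$
\sum_o(\pi_o^++\pi_o^--2r_o)=2\Big(1-\sum_or_o\Big)\le 2\,\frac{q_{n+1}-\beta q_n}{q_{n+1}^\st}\le C(e^{\varepsilon_n}-1).
$$
So $\varrho=\pi_o^+/r_o$ satisfies $\varrho+\varrho^{-1}-2\le Ce^{\bar\varepsilon_n}(e^{\bar\varepsilon_n}-1)$. It follows that $\log\varrho\le C(\sqrt{\bar\varepsilon_n}+\bar\varepsilon_n)$.

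Along a digit word the numbers $r_o$ telescope. By Lemma~\ref{l.Q},
$$
\log\|K_n(o,x(E))\|^2\le C\sum_{0<j<n}\big(\sqrt{\bar\varepsilon_j}+\bar\varepsilon_j\big)+O_V(1).
$$
For $dN$-almost every $E$, the averages of $\varepsilon_j$ converge to $\eta=\chi-\log\beta$, again by Lemma~\ref{l.Q}. The Cauchy--Schwarz inequality gives $h\ge\chi-C(\sqrt\eta+\eta)$. By Theorem~\ref{t.known}(c), $\eta\to0$ as $V\to0$. Hence $D\to1$.
\end{proof}

\section{The Distribution of the Expansion Rates}\label{s.equi}

This section is devoted to the following non-concentration estimate.

\begin{Prop}\label{p.equi}
Let $r$ be large, $R=e^r$, and $r^{9/2}\le n\le r^6$. Let $u$ be a word with $|u|\le n/2$ and let $\mathcal I$ be an interval of length $1/R$. Then at most $C\beta^{n-|u|}/R$ initial words $w$ of length $n$ end in $u$ and satisfy $\log\sigma(w)\in\mathcal I$.
\end{Prop}

\subsection{The Temporal Distance}

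Consider four points $x_{il}\in\Omega$, $i,l\in\{0,1\}$, whose itineraries agree at the places $0,\dots,n-1$. Suppose that the part at places $\ge n$ depends only on $i$ and the part at negative places depends only on $l$. We call this a \emph{$k$-rectangle of length $n$} if the two pasts differ somewhere in $[-k,-1]$ and the two futures differ somewhere in $[n,n+k)$.

For a function $g$, write $\square g=g(x_{11})-g(x_{10})-g(x_{01})+g(x_{00})$. The \emph{temporal distance} of the rectangle is
$$
\Delta=\sum_{j\in\Z}\square(\tau\circ f^j).
$$

\begin{Lm}\label{l.anosov}
There is a H\"older function $A$ on $\Omega$ with $A(p_*)\ne0$ such that, for every $k$-rectangle of length $n$,
$$
\Big|\Lambda_n(x_{00})\Delta-\mathcal A\sum_{j=0}^{n-1}A(f^jx_{00})\Big|\le C_k
$$
for some number $\mathcal A$ with $C_k^{-1}\le|\mathcal A|\le C_k$.
\end{Lm}

\begin{proof}
Constants in this proof may depend on $k$. We work in the three-dimensional manifold $\widehat S$, with one chart around each Markov rectangle. Around $p_*$ we use the coordinates $X,Y$ of \eqref{e.normal} and the slope $dY/dX$. Adding a smooth coboundary to $\tau$ does not change $\Delta$. So we may assume that $\tau$ is computed with the length $|dX|$ near $p_*$.

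The set $\Omega$ is hyperbolic in $\widehat S$ as well. It has an invariant H\"older splitting into three lines. One lies over the unstable direction, one lies over the stable direction, and the third is tangent to the fiber. Their growth rates are $\asymp\Lambda_n$, $\Lambda_n^{-1}$, and $\Lambda_n^{-2}$. The second line exists because the fiber is contracted more strongly than the stable direction. Let $e^u$ and $e^s$ be H\"older vector fields that span the first two lines and whose projections to $S$ span area one. Then $e^u\otimes e^s$ is invariant.

Write $x^j=f^jx_{00}$, $\Lambda_j=\Lambda_j(x_{00})$, and $\epsilon_j=\theta^j+\theta^{n-j}$. In the charts, put
$$
\xi_j=f^jx_{10}-x^j,\qquad\eta_j=f^jx_{01}-x^j,\qquad W_j=\square(f^j).
$$
By Proposition~\ref{p.standard}(a), $|\xi_j|\asymp\Lambda_j/\Lambda_n$ and $|\eta_j|\asymp1/\Lambda_j$, and the opposite sides obey the same bounds.

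Let $j_0$ be a large constant. Using the two short sides and the Lipschitz continuity of $\tau$, we see that the terms of $\Delta$ with $j\notin[j_0,n-j_0]$ contribute $O(1/\Lambda_n)$. In the same way, $|W_{j_0}|+|W_{n-j_0}|\le C/\Lambda_n$. The lemma is now clear for bounded $n$, so let $n$ be large and $j_0\le j\le n-j_0$.

The vector $\xi_j$ is a chord of an unstable manifold. So it equals $u_je^u+O(|\xi_j|^2)$ for a scalar $u_j$. The projection of $\eta_j$ to $S$ is a chord of a stable manifold, so the $e^u$-component of $\eta_j$ is $O(\Lambda_j^{-2})$. Since $\eta_{j+1}=Df\,\eta_j+O(\Lambda_j^{-2})$, its fiber component is $O(j\Lambda_j^{-2})$. So $\eta_j=s_je^s+O(\theta^j/\Lambda_j)$.

The same recursions show that $u_js_j$ changes by $O(\epsilon_j/\Lambda_n)$ in one step. Let $\mathcal A/\Lambda_n$ be its value at $j=\lfloor n/2\rfloor$. Then $|\mathcal A|\asymp1$ and
$$
\Lambda_n\,\xi_j\otimes\eta_j=\mathcal A\,e^u\otimes e^s+O(\epsilon_j).
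$$
Put $w_j=\Lambda_nW_j$. For every smooth $g$, Taylor's formula at $x^j$ gives
\begin{equation}\label{e.taylor}
\Lambda_n\,\square(g\circ f^j)=Dg\,w_j+\mathcal A\,D^2g(e^u,e^s)+O\big(\epsilon_j(1+|w_j|)\big).
\end{equation}

By hyperbolicity, the equation
$$
\mathcal W(fx)=Df\,\mathcal W(x)+D^2f(e^u,e^s)(x)
$$
has a unique bounded solution $\mathcal W$ on $\Omega$, and it is H\"older. Apply \eqref{e.taylor} with $g=f$. It shows that $w_j-\mathcal A\mathcal W(x^j)$ solves the linear recursion given by $Df$, with forcing $O(\epsilon_j(1+|w_j|))$ and bounded values at both ends. Solve for the contracting components forward and for the expanding component backward. If $j_0$ is large enough, this first gives $\max|w_j|\le C$. It then gives $w_j=\mathcal A\mathcal W(x^j)+O(\epsilon_j)$, with a larger $\theta$.

Now apply \eqref{e.taylor} with $g=\tau$ and sum over $j$. This proves the estimate, with
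$$
A=D\tau\,\mathcal W+D^2\tau(e^u,e^s).
$$
By \eqref{e.normal}, near $p_*$ we have $\tau=\log\lambda+2\varkappa XY$ up to terms of third order in the three coordinates. So $D\tau=0$ at $p_*$, and $A(p_*)$ is a non-zero multiple of $\varkappa$. Lemma~\ref{l.twist} completes the proof.
\end{proof}

\begin{Cor}\label{c.slots}
There is an integer $k_1$ with the following property. Given $x\in\Omega$ and $n\ge1$, there are two admissible ways of refilling the places $[-k_1,-1]$ of its itinerary, and two of refilling the places $[n,n+k_1)$, such that the four resulting points satisfy
$$
c\le\Lambda_n(x)|\Delta|\le Cn .
$$
\end{Cor}

\begin{proof}
Choose $k$ such that any two letters are joined by at least two words of length $k$. On the left, take two fillings that differ within the last $k$ places.

On the right, start both fillings with the same word of length $k$ leading to the letter of $p_*$, followed by $l$ copies of that letter. Let them differ within the next $k$ places. We obtain a $k$-rectangle of length $n+k+l$.

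The sums of $A$ in Lemma~\ref{l.anosov} for $l=0$ and for $l=l_0$ differ by $l_0A(p_*)+O(1)$, where the error does not depend on $l_0$. For a large fixed $l_0$, one of the two sums has modulus at least $2C_k^2$. This gives the lower bound, with $k_1=3k+l_0$. The upper bound holds because $A$ is bounded.
\end{proof}

\subsection{Proof of Proposition~\ref{p.equi}}

Let $\mathcal N$ be the set of initial words of length $n$ that end in $u$, so that $\#\mathcal N\le C\beta^{n-|u|}$. We claim that
\begin{equation}\label{e.char}
\Big|\sum_{w\in\mathcal N}e^{ib\log\sigma(w)}\Big|\le\frac{\#\mathcal N}{R}\qquad\text{for }1\le|b|\le R .
\end{equation}
Majorizing the indicator function of $\mathcal I$ by a Fej\'er kernel bounds the number in question by
$$
\frac CR\int_{-R}^R\Big|\sum_{w\in\mathcal N}e^{ib\log\sigma(w)}\Big|\,db .
$$
So \eqref{e.char} implies the proposition.

Fix $b$, and let $L=\lceil C_2r\rceil$ with $C_2$ large. Cut the first half of each word into $\asymp n/L$ blocks of length $4L$. In each block we mark two \emph{slots} of length $k_1$. The left slot starts at offset $L$. Let $e$ be the $C_3L|b|$-minimal word that begins immediately after it, where $C_3$ is a large constant. The right slot begins immediately after $e$. If $C_2$ is large, then $|e|\le L$. So slots in different blocks are at least $L$ apart, and at least $L$ away from the ends of the word.

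The positions of the slots do not depend on their contents. Hence $\mathcal N$ splits into classes of words that agree outside the slots. Each class is the product, over the blocks, of the sets of admissible fillings, and these sets have bounded size.

Fix a class and a reference word in it. Let $\Phi_i$ be the change in $\log\sigma$ when only block $i$ of the reference word is refilled. Recall that $\log\sigma(w)$ is the sum of $\log|p_0'(E_w)|$ and the terms $\tau(f^jx(E_w))$. By the last statement of Proposition~\ref{p.standard}(a), we have on this class
$$
\log\sigma(w)=\mathrm{const}+\sum_i\Phi_i+O(n\theta^{L/2}).
$$
For the same reason, the alternating sum of $\Phi_i$ over two left and two right fillings equals the corresponding temporal distance, up to $O(\theta^{L/2})$. For large $C_2$, these errors are at most $R^{-3}$.

Since $\Lambda(e)\asymp C_3L|b|$, Corollary~\ref{c.slots} provides four fillings of block $i$ with $c/L\le|b\Delta|\le1$, provided $C_3$ is large. Two of the four numbers $e^{ib\Phi_i}$ then differ by at least $c/L$. So the average of $e^{ib\Phi_i}$ over all fillings of the block has modulus at most $1-c/L^2$.

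Therefore the average of $e^{ib\log\sigma}$ over the class has modulus at most
$$
\exp(-cn/L^3)+R^{-2}\le\exp(-cr^{3/2})+R^{-2}\le R^{-1}.
$$
This proves \eqref{e.char}.\qed

\section{The Higher-Dimensional Models}\label{s.hd}

The spectral measure of $H^{(d)}_{\mathbf V,\boldsymbol\omega}$ for a standard basis vector is the convolution of the corresponding one-dimensional spectral measures; see \cite[Section~6]{DG11}. It follows that $\mu_{V_1,\omega_1}*\dots*\mu_{V_d,\omega_d}$ is a spectral measure of maximal type. It has no atoms, because its factors have none \cite{DL}. We have to decide whether it is absolutely continuous or singular. We fix one piece of each $\Sigma_{V_j}$ as before, and mark the objects that belong to the $j$th factor with an index $j$.

\subsection{A Local Fourier Estimate}

The next proposition concerns a single factor. At frequency $e^t$, the pieces of $\nu^N_\omega$ of length $Re^{-t}$ have, on average, the Fourier decay that corresponds to their dimension.

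\begin{Prop}\label{p.fourier}
Let $0<s<D$, let $t$ be large, and put $R=\exp(t^{1/5})$. For all sufficiently large $N$, there are a decomposition $\nu_\omega^N=\nu_{\rm bad}+\sum_w\nu_w$ into positive measures and numbers $\mathsf p_w>0$, all depending on $\omega$, with the following properties. Each $\nu_w$ is supported in an interval of length $CRe^{-t}$, and
$$
\E\,\nu_{\rm bad}(\R)\le CR^{-c},\qquad\E\sum_w\mathsf p_w\le C,\qquad\E\sum_w\frac{|\widehat\nu_w(\xi)|^2}{\mathsf p_w}\le CtR^{-s}
$$
whenever $e^{t-1}\le|\xi|\le e^{t+1}$. The constants do not depend on $t$, $N$, or $\xi$.
\end{Prop}

\begin{proof}
All quantities below depend only on $o=o|_N$. For non-negative quantities we may therefore bound $\E$ by $C\beta^{-N}\sum_o$.

\emph{The decomposition.} Let $w$ run over the initial $e^t/R$-minimal words. They satisfy $|w|\asymp t$ and $\sigma(w)\asymp e^t/R$. Choose $k\asymp\log R$ with $\theta^k\le R^{-2}$. Split an initial word of length $N$ as
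$$
wv=w_1u_1u_2v,\qquad|u_1|=|u_2|=k,\qquad u=u_1u_2 .
$$
Split the digit word as $o=o^1o^2o^3$, with lengths $|w_1u_1|$, $k$, and $|v|$.

Let $v'$ be the $R$-minimal prefix of $v$, and let $o'$ be the prefix of $o^3$ of the same length. Call $v$ \emph{good} if $m(o',v')\le R^{-s}$. Set
$$
\nu_w=\sum_{v\text{ good}}m(o,wv)\,\delta_{E_{wv}},\qquad\mathsf p_w=m(o^1,w_1u_1)\,m(o^2,u_2),
$$
and let $\nu_{\rm bad}$ be the remainder. The measure $\nu_w$ is supported in $I_w$. By \eqref{e.m}, $\E\sum\mathsf p_w\le C\sum\beta^{-|w|}\le C$. By \eqref{e.m}, Proposition~\ref{p.weights}(b), and Lemma~\ref{l.ld},
$$
\E\,\nu_{\rm bad}(\R)\le C\sum_w\beta^{-|w|}\sum_{(o',v')\text{ not good}}\beta^{-|v'|}m(o',v')\le CR^{-c}.
$$

\emph{Separating the past from the future.} Put $j=|w_1u_1|$, and define
$$
G^-=\frac{K_j(o^1,x_w)}{\Lambda_j(x_w)^{1/2}},\qquad G^+_v=\frac{K_{N-j}(o^2o^3,f^kx_{uv})}{\Lambda_{N-j}(f^kx_{uv})^{1/2}} .
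$$
Then $\|G^-\|^2\le Cm(o^1,w_1u_1)$ and $\|G_v^+\|^2\le Cm(o^2,u_2)m(o^3,v)$. Apply Lemma~\ref{l.hol}(b) to $x_{wv}$ and $x_w$, and Lemma~\ref{l.hol}(a) to $f^{|w_1|}x_{wv}$ and $x_{uv}$. This gives
\begin{equation}\label{e.factor}
m(o,wv)=\|G_v^+G^-\|^2+O\big(\theta^k\,\mathsf p_w\,m(o^3,v)\big).
\end{equation}

Define the matrix valued measure
$$
\mathbf n=\frac1{m(o^2,u_2)}\sum_{v\text{ good}}(G_v^+)^TG_v^+\,\delta_{\zeta(u,v)} .
$$
It depends on $|w|$, $u$, $o^2$, and $o^3$, but not on the letters of $w_1$ or $o^1$. Note that $\|G_v^+G^-\|^2=\tr\big((G_v^+)^TG_v^+\,G^-(G^-)^T\big)$. Now use \eqref{e.factor}, Proposition~\ref{p.standard}(c), and the bound $\sum_vm(o^3,v)\le C$. Since $|\xi|/\sigma(w)\asymp R$ and $R\theta^k\le R^{-1}$, we obtain
\begin{equation}\label{e.nuw}
|\widehat\nu_w(\xi)|\le C\,\mathsf p_w\Big(\big\|\widehat{\mathbf n}\big(|\xi|/\sigma(w)\big)\big\|+R^{-1}\Big).
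\end{equation}

\emph{Averaging over the scale.} The positive measure $\tr\mathbf n$ has bounded mass and bounded support. By Proposition~\ref{p.standard}(c), an interval of length $1/R$ contains points $\zeta(u,v)$ for only boundedly many prefixes $v'$. By \eqref{e.m} and Proposition~\ref{p.weights}(b), the good words with a given prefix $v'$ contribute at most $Cm(o',v')\le CR^{-s}$. So $\tr\mathbf n$ gives mass at most $CR^{-s}$ to every interval of length $1/R$.

Smoothing at scale $1/R$ and applying Plancherel's theorem, we find
$$
\int_{-CR}^{CR}\big(\|\widehat{\mathbf n}\|^2+\|\widehat{\mathbf n}'\|^2\big)\le CR^{1-s},\quad\text{and hence}\quad\sum_{0\le l\le CR}\ \sup_{[l,l+1]}\|\widehat{\mathbf n}\|^2\le CR^{1-s}.
$$
For $l\asymp R$, the condition $|\xi|/\sigma(w)\in[l,l+1]$ confines $\log\sigma(w)$ to an interval of length $O(1/R)$. Proposition~\ref{p.equi} applies, because $|w|\asymp(\log R)^5$. So for fixed $n=|w|$, $u$, $o^2$, and $o^3$,
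$$
\sum_{w_1}\Big(\big\|\widehat{\mathbf n}\big(|\xi|/\sigma(w)\big)\big\|^2+R^{-2}\Big)\le C\beta^{n-2k}R^{-s}.
$$

Square \eqref{e.nuw} and divide by $\mathsf p_w$. Sum first over $o^1$, using \eqref{e.m}, and then over $w_1$. The result is at most $C\beta^{n-2k}R^{-s}m(o^2,u_2)$. Summing over $o^2$, $u$, and $o^3$ gives at most $C\beta^NR^{-s}$. There are $O(t)$ values of $n$, and the proposition follows.
\end{proof}

\subsection{Absolutely Continuous Spectrum}

\begin{proof}[Proof of Theorem~\ref{t.main}(a)]
Choose $0<s_j<D(V_j)$ with $\sum s_j>1$. Let $(\varphi_t)_{t\ge0}$, $t$ an integer, be a Littlewood--Paley family. For $t\ge1$ this means $\widehat\varphi_t(\xi)=\widehat\varphi(e^{-t}\xi)$, where $\widehat\varphi$ is smooth and supported in $e^{-1}\le|\xi|\le e$. The function $\widehat\varphi_0$ is smooth and compactly supported, and $\sum\widehat\varphi_t=1$.

Let $t$ be large and $R=\exp(t^{1/5})$. If a positive measure $\nu$ is supported in an interval of length $CRe^{-t}$, then the Cauchy--Schwarz inequality and the decay of $\varphi$ give
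\begin{equation}\label{e.L1}
\|\varphi_t*\nu\|_1\le C(Re^{-t})^{1/2}\|\varphi_t*\nu\|_2+CR^{-1}\nu(\R).
\end{equation}

Put $\boldsymbol\nu^N=\nu^N_{1,\omega_1}*\dots*\nu^N_{d,\omega_d}$, and decompose each factor by Proposition~\ref{p.fourier}. The factors have bounded mass by Proposition~\ref{p.weights}(b). So the terms that involve some $\nu_{\rm bad}$ have expected total mass at most $CR^{-c}$. For $\mathbf w=(w^1,\dots,w^d)$, let $\nu_{\mathbf w}$ be the convolution of the measures $\nu_{j,w^j}$, and let $\mathsf p_{\mathbf w}=\prod_j\mathsf p_{j,w^j}$. The phases are independent, so
\begin{align*}
\Big(\E\sum_{\mathbf w}\|\varphi_t*\nu_{\mathbf w}\|_2\Big)^2&\le\Big(\E\sum_{\mathbf w}\mathsf p_{\mathbf w}\Big)\,\E\sum_{\mathbf w}\frac{\|\varphi_t*\nu_{\mathbf w}\|_2^2}{\mathsf p_{\mathbf w}}\\
&\le C\int|\widehat\varphi_t(\xi)|^2\prod_{j=1}^d\E\sum_w\frac{|\widehat\nu_{j,w}(\xi)|^2}{\mathsf p_{j,w}}\,d\xi\le Ce^tt^dR^{-\sum s_j}.
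\end{align*}
Together with \eqref{e.L1}, this gives, for all sufficiently large $N$,
$$
\E\|\varphi_t*\boldsymbol\nu^N\|_1\le Ct^{d/2}R^{(1-\sum s_j)/2}+CR^{-c}.
$$
The right side is summable in $t$.

So there are integers $t_N\to\infty$ such that $\E\sum_{t\le t_N}\|\varphi_t*\boldsymbol\nu^N\|_1$ is bounded in $N$. By Fatou's lemma, for almost every $\boldsymbol\omega$ the sum is bounded along a subsequence. Along a further subsequence, each $\nu^N_{j,\omega_j}$ converges weakly to a measure $\nu_j$. Then
$$
\sum_{t\ge0}\|\varphi_t*\nu_1*\dots*\nu_d\|_1<\infty,
$$
so $\nu_1*\dots*\nu_d$ has an $L^1$ density. By Proposition~\ref{p.weights}(c), $\mu_{V_j,\omega_j}\le C\nu_j$ on the chosen piece. Hence the convolution of these restrictions is absolutely continuous. Summing over the choices of pieces completes the proof.
\end{proof}

\subsection{Singular Continuous Spectrum}

We extend each $\G_j$ to two-sided sequences. For $y\in Y_j$ and $t\ge0$, let $y(t)$ be the word $y_0\dots y_{n-1}$ whose itinerary is $e^t$-minimal. For $\mathbf y=(y^1,\dots,y^d)$, put
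$$
X_j(t)=\log m_j(y^j(t))+D(V_j)\,t,\qquad X(t)=\sum_{j=1}^dX_j(t).
$$
By \eqref{e.lln}, $X_j(t)/t\to0$ almost surely with respect to $\G_1\times\dots\times\G_d$. The next lemma is needed for the critical case. Its first step is a subadditive form of Atkinson's recurrence argument \cite{At}.

\begin{Lm}\label{l.sup}
Almost surely, $X(t)$ is unbounded above along the integers.
\end{Lm}

\begin{proof}
Let $\Phi^t$ be the product of the suspension flows over the shifts $Y_j$ with roof functions $\tau_j$. It preserves a finite measure, namely the product of the suspensions of the $\G_j$. Regard $X(t)$ and $X_j(t)$ as functions on the suspension through the base point. In time $t$, the $j$th flow passes $|y^j(t)|+O(1)$ letters. So by \eqref{e.m} there is $C_0$ such that
\begin{equation}\label{e.subadd}
X(t+t')\le X(t)+X(t')\circ\Phi^t+C_0,
\end{equation}
and the same holds for each $X_j$.

\emph{Step 1: almost surely, $X(t)\ge-C_0-1$ for infinitely many integers $t$.} Otherwise there are an integer $t_0$ and a set of positive measure on which $X(t)\le-C_0-1$ for all integers $t\ge t_0$. Almost every point of this set returns to it under $\Phi^{t_0}$ with positive frequency. By \eqref{e.subadd}, $X\le-l$ at the $l$th return time. This contradicts $X(t)/t\to0$.

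\emph{Step 2: $X$ is not bounded above as a function of $(\mathbf y,t)$.} For each $j$ and $t>0$, some $y^j$ has $X_j(t)\ge-C_0-1$. Otherwise \eqref{e.subadd} would give $X_j$ a negative drift. So if $X$ is bounded above, then $X_1\le M$ for some $M$.

Suppose that, in addition, $X_1(t_0)<-M-2C_0-1$ for some $y^1$ and $t_0$. This inequality holds on a cylinder, which almost every orbit visits with positive frequency. Cutting the time axis at such visits and using \eqref{e.subadd} again gives a negative drift.

Hence $X_1$ is bounded on both sides, that is, $m_1(o,e)\asymp\Lambda(e)^{-D(V_1)}$ for all words. Summing over $o$ gives $m_1(o,e)\asymp\beta^{-|e|}$. This contradicts Lemma~\ref{l.nonflat}.

\emph{Step 3.} Given $M$, Step~2 provides an integer $t_M$ and words $\bar y^j=y^j(t_M)$ for which $X(t_M)\ge M$. Condition on the words $y^j(t)$ at an integer time $t$. By \eqref{e.quasi} and \eqref{e.gibbs}, with conditional probability at least $c_M>0$, each $y^j(t)$ is followed by the connecting word from \eqref{e.quasi} and then by $\bar y^j$. In that case
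$$
X(t+t_M)\ge X(t)+M-C,
$$
with $C$ independent of $M$. By Step~1, the conditional probability of the event $\{\sup X\ge M-C-C_0-1\}$ is at least $c_M$ for infinitely many $t$. By L\'evy's zero-one law, this event has full measure. Since $M$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}(b)]
Fix $M$. Since $\sum D(V_j)\le1$, Lemma~\ref{l.sup} shows that almost surely there is a first integer $t$ with
\begin{equation}\label{e.stop}
\prod_{j=1}^dm_j(y^j(t))\ge e^{M-t}.
\end{equation}
The tuples of words $(o^j,e^j)=y^j(t)$ obtained in this way define disjoint cylinders, whose union has full measure.

Given $\boldsymbol\omega$, keep those tuples for which every $e^j$ is initial and every $o^j$ is a prefix of the digit sequence of $\omega_j$. Let $B_M(\boldsymbol\omega)$ be the union of the corresponding sets $I_{e^1}+\dots+I_{e^d}$. The joint law of digits and itineraries under $d\mu_{V_j,\omega_j}\,d\omega_j$ is bounded by $C\G_j$. So for almost every $\boldsymbol\omega$, the convolution of the restricted spectral measures is carried by $B_M(\boldsymbol\omega)$.

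The sum set of a tuple stopped at time $t$ has diameter at most $Ce^{-t}$. A given tuple is kept with probability at most $C\prod_j\beta^{-|e^j|}$. By \eqref{e.stop} and \eqref{e.gibbs},
$$
\E\,\mathrm{Leb}(B_M)\le Ce^{-M}\sum_{\text{tuples}}\ \prod_{j=1}^d\beta^{-|e^j|}m_j(o^j,e^j)\le Ce^{-M}.
$$
Thus, almost surely, the convolution is carried by the null set $\bigcap_{M\in\mathbb N}B_M(\boldsymbol\omega)$. This holds for every choice of pieces, and we have already noted that there are no atoms.
\end{proof}

Corollary~\ref{c.square} follows from Theorems~\ref{t.dim} and \ref{t.main}.

\subsection{The Density of States}

\begin{proof}[Proof of Theorem~\ref{t.dos}]
Replace $m(o,e)$ by $\beta^{-|e|}$. Then \eqref{e.m}, \eqref{e.quasi}, and Proposition~\ref{p.weights}(b) hold trivially. The measure $\G$ becomes the measure of maximal entropy, so $D$ is replaced by $\log\beta/\chi=D_N$. The factorization \eqref{e.factor} holds exactly, with the scalars $G^-=\beta^{-j/2}$ and $G_v^+=\beta^{-(N-j)/2}$. By \eqref{e.N}, every weak limit point of the measures $\beta^{-N}\sum_e\delta_{E_e}$ dominates a multiple of $dN$ on the chosen piece. So the proofs of Proposition~\ref{p.fourier} and Theorem~\ref{t.main}(a) apply, and they give the first statement.

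By Theorem~\ref{t.known}(c), there is a smallest $V_*>0$ with $D_N(V_*)=\frac12$, and $D_N>\frac12$ on $(0,V_*)$. By Theorem~\ref{t.dim}, $D(V_*)<\frac12$, and hence $D<\frac12$ on some interval $(V_*-\varepsilon,V_*)$. On this interval $dN_V*dN_V$ is absolutely continuous, while Theorem~\ref{t.main}(b) shows that the spectrum is almost surely purely singular continuous.
\end{proof}

\end{document}
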